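# Active hierarchical clustering without assumptions: a (1+ε)-optimal tree from O(n log n) comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eriksson, Dasarathy, Singh and Nowak showed that a hierarchy can be learned from a near-linear number of adaptively chosen similarities if the data follow a tree exactly, or follow a balanced tree with random errors. We give a guarantee that needs no assumption on the data. For every similarity matrix, $O_\varepsilon(n\log n)$ queries and time suffice to find a hierarchy that violates, in expectation, at most $1+\varepsilon$ times as many triplet comparisons as the best hierarchy. This number of comparisons is optimal up to a constant factor even without errors. The same result holds for quartets. It gives randomized approximation schemes for Minimum Quartet Inconsistency, where the best known ratio was $O(n^2)$, and for the median tree problem, where it was 2.

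## 1. Introduction

### 1.1 Results

All trees are binary and leaf-labelled, and $T|Y$ is the restriction of $T$ to the leaves $Y$. A *cluster* of a rooted tree is the set of leaves below a vertex. A rooted tree determines the *outlier* of each triple of leaves: the leaf outside the smallest cluster containing the other two. An unrooted tree determines one of three topologies $xy|zw$ on each *quartet*, or set of four leaves.

In the **triplet problem** on a set $X$ of $n$ items, each triple $q$ has an arbitrary distribution over its three possible outliers and a symbol $\bot$ ("no answer"). A query to $q$ returns an independent sample $A_q$. The **quartet problem** is defined in the same way for unrooted trees. Put
$$\operatorname{err}_T(q)=\Pr[A_q\ne T|q],\qquad \operatorname{cost}(T)=\sum_q\operatorname{err}_T(q),\qquad \mathrm{OPT}=\min_T\operatorname{cost}(T).$$
The distributions may be point masses, so errors may be adversarial and persistent.

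**Theorem 1.** For both problems and every $\varepsilon\in(0,1)$, a randomized algorithm returns a tree $T$ with
$$\mathbb E\operatorname{cost}(T)\le(1+\varepsilon)\,\mathrm{OPT}.$$
In expectation it uses $\operatorname{poly}(1/\varepsilon)\,n\log n$ queries and $\operatorname{poly}(1/\varepsilon)\,n\log n+2^{\operatorname{poly}(1/\varepsilon)}n$ time.

By Markov's inequality, accuracy $\varepsilon\eta$ gives $\operatorname{cost}(T)\le(1+\varepsilon)\mathrm{OPT}$ with probability at least $1-\eta$.

The dependence on $n$ is optimal. If the answers come from a tree, then $\mathrm{OPT}=0$ and that tree must be identified. There are $2^{\Omega(n\log n)}$ trees, and each answer has three possible values.

**Corollary 2.** Each of the following objectives can be minimized within an expected factor $1+\varepsilon$, with the bounds of Theorem 1.

1. **Hierarchical clustering from arbitrary similarities.** The number of triples for which the hierarchy has outlier $z$ but $s_{xy}>\max(s_{xz},s_{yz})$ fails. A query reads one similarity.
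2. **Minimum Quartet Inconsistency and Minimum Rooted Triplet Inconsistency on complete inputs.** The number of violated topologies, given one for every quartet or triple.
3. **Median tree.** The sum of quartet or triplet distances to $k$ given trees on $X$, after $O(kn)$ preprocessing time.
4. **Feedback arc set in tournaments.** The number of backward arcs of a linear order.

### 1.2 Previous results

*Active clustering.* Eriksson et al. [11] use $3n\log_{3/2}n$ similarities under their tight clustering condition, which is the case $\mathrm{OPT}=0$ of Corollary 2(1). With independent errors at a small rate and a balanced tree, they recover the clusters of size $\Omega(\log n)$ from $O(n\log^2n)$ similarities. Krishnamurthy et al. [17] also assume stochastic noise and balance. Emamjomeh-Zadeh and Kempe [10] use $O(n\log n)$ queries for any tree, but require independent errors on repeated queries. Arvanitakis et al. [4] treat random noisy quartet samples. None of these results competes with the best tree on arbitrary data.

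*Approximation.* To my knowledge, the best previous bounds for the remaining problems are as follows. The first three allow the entire input to be read.

| Problem | Previous bound | Here |
|---|---|---|
| Minimum Quartet Inconsistency | ratio $O(n^2)$; improving it is an open problem in [13] | $1+\varepsilon$ |
| Complete triplet inconsistency (see [8]) | no constant ratio | $1+\varepsilon$ |
| Median tree | ratio 2 [5, 18] | $1+\varepsilon$ |
| Tournaments, ratio $1+\varepsilon$ | $n\operatorname{poly}(\log n,1/\varepsilon)$ queries [1, 2] | $O_\varepsilon(n\log n)$ queries |

The known schemes for *maximizing* quartet agreement [14, 20] have additive error $\varepsilon n^4$, so they give no ratio for minimization. Exact parameterized algorithms are known [19, 21]. The three tree problems are NP-hard [6, 8, 18], so time $\operatorname{poly}(n,1/\varepsilon)$ is impossible unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

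Our constants are large and not optimized. Theorem 1 is an approximation guarantee, and does not subsume exact-recovery theorems for random noise.

### 1.3 Method

The outline comes from the ranking scheme of Kenyon-Mathieu and Schudy [16]; see also [1, 15]. We start from a constant-factor solution, relocate single items, divide recursively, and use an additive approximation where errors are dense. There are three new ingredients:

- a constant-factor analysis of quicksort for trees (§2);
- a lemma that compares leaf placements in a known tree and in the unknown optimum (§5);
- a concave potential, which shows that constant-size samples suffice although the recursion has logarithmic depth (§6).

All constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. Let $d(T,T')$ count the triples or quartets on which two trees differ. If they differ on $q$, then $\operatorname{err}_T(q)+\operatorname{err}_{T'}(q)\ge1$. Hence
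$$|\operatorname{cost}(T)-\operatorname{cost}(T')|\le d(T,T')\le \operatorname{cost}(T)+\operatorname{cost}(T').\tag{1}$$
The same holds for any subfamily of triples or quartets.

## 2. A constant-factor approximation

**Build$(U)$.** If $|U|\le2$, return the only rooted tree. Otherwise choose a uniform *anchor* $p\in U$ and compute $(B_1,\dots,B_r)=\mathrm{Sort}(U\setminus\{p\})$. Starting from the leaf $p$, join $\mathrm{Build}(B_1),\dots,\mathrm{Build}(B_r)$ in this order, each time under a new root.

**Sort$(S)$.** If $S$ is empty, return the empty list. Otherwise choose a uniform pivot $v\in S$ and query $\{p,v,x\}$ for every other $x\in S$. Say that $x$ is *above*, *below* or *tied with* $v$ according as the outlier is $x$, $v$ or $p$. Return Sort of the items below, then the *bucket* consisting of $v$ and the tied items, then Sort of the items above.

**Proposition 3.** Build$(X)$ takes expected time $O(n\log n)$. For every rooted tree $T^*$, its output satisfies $\mathbb E\,d(T,T^*)=O(\operatorname{cost}(T^*))$.

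*Proof.* No triple is queried twice, so we may fix all answers in advance, replacing $\bot$ by an arbitrary outlier.

*Running time.* Suppose $t\geq1$ items of a set $S$ each have more than $0.9|S|$ items of $S$ above them. One of the $t$ has at most $(t-1)/2$ of the others above it, so $t<0.2|S|$. The same holds for "below". Therefore:

$(*)$ With probability at least $0.6$, a uniform pivot has at most $0.9|S|$ items above it and at most $0.9|S|$ below it.

In the first Sort call of Build$(U)$, symmetry shows that the expected number of tied items is $(|U|-2)/3$. So the bucket exceeds $0.9|U|$ with probability less than $0.4$. Now follow one item through the Sort calls containing it. Within any two consecutive calls, its set shrinks by a factor $0.9$ with probability at least $0.6\cdot0.2$. It thus takes part in $O(\log n)$ calls in expectation.

*Accuracy.* Let $\mathrm{Err}(K)$ be the set of triples in $K$ whose answer differs from $T^*$. We prove the following by induction on $|U|$. The case $K=U=X$ gives the proposition.

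> Let $K\subseteq U$, $k=|K|$ and $j=|U\setminus K|$. The expected number of triples in $K$ on which Build$(U)$ and $T^*$ differ is at most $C_1|\mathrm{Err}(K)|+C_2jk^2$.

Assume $k\ge3$. The event $p\notin K$ has probability at most $j/k$ and contributes at most $jk^2$. So fix $p\in K$.

The subtrees hanging off the path from $p$ to the root of $T^*|K$ divide $K\setminus\{p\}$ into *classes*, ordered from low to high. This is a weak order, meaning a linear order with ties. A *top* item of a set is one that is maximal in this order. Let $\omega(t)$ be the size of the smallest cluster of $T^*|K$ containing a triple $t$. For a pair $e$, put $\omega(e)=\omega(e\cup\{p\})$. This weight depends only on the top class of $e$ and increases with it.

**Step 1: pivots outside $K$.** A Sort call with anchor $p$ is *clean* if all Sort calls with anchor $p$ that led to it had pivots in $K$. If a clean call on $S$ picks a pivot outside $K$, *write off* all triples of $K$ with at least two items in $S$.

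Fix $y\notin K$ and follow the clean calls containing it. In one with $\sigma=|S\cap K|\ge1$, the item $y$ is picked with probability at most $1/\sigma$, which writes off at most $\sigma^2k$ triples. The chain continues only if the pivot is in $K$. By $(*)$ applied to $S\cap K$, the expected next value of $\sigma$ is at most $0.94\sigma$. Summing, the expected write-off is $O(jk^2)$.

**Step 2: wrong pairs.** We use a weighted form of the triangle argument of [3]. A pair in $K\setminus\{p\}$ is *settled* if a clean call with pivot in $K$ contains it and does not pass both items to the same Sort subcall. A settled pair is *wrong* if the relative order of its buckets differs from that of its classes. A pair $e$ is *mislabelled* if $e\cup\{p\}\in\mathrm{Err}(K)$. We claim
$$\mathbb E\sum_{e\text{ wrong}}\omega(e)\le4\sum_{e\text{ mislabelled}}\omega(e).\tag{2}$$

Call a triple $t\subseteq K\setminus\{p\}$ *bad* if the answers for its three pairs do not form a weak order. A wrong pair that is not mislabelled was settled by a pivot that completes it to a bad triple.

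Let $\pi_t$ be the probability that some clean call contains $t$ and picks a specified item of $t$. This does not depend on the item. In a bad triple, no item has both others above it or both below it, so picking any item settles the opposite pair. A pair is settled only once, so $\sum_{t\supset e,\ t\text{ bad}}\pi_t\le1$.

Every bad triple has a mislabelled pair $e_t$ containing a top item. Indeed, if the top item is unique and both its pairs are correctly labelled, the triple is not bad. If it is not unique, every pair contains a top item. The pair $e_t$ has maximum weight in $t$. So wrong pairs that are not mislabelled contribute at most $\sum_{t\text{ bad}}3\pi_t\omega(e_t)$, which proves (2).

**Step 3: spoiled triples.** A wrong pair $e$ *spoils* the triple $e\cup\{p\}$. It also spoils each triple $t$ with $e\subset t\subseteq K\setminus\{p\}$ that has a top item in $e$. It thus spoils at most $\omega(e)$ triples. Let $Y$ be the number of spoiled triples.

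A triple that is not written off, not spoiled, and not inside one bucket is resolved correctly. This is immediate if it contains $p$. If it has a unique top item, that item is placed above the other two. Otherwise all three of its pairs are ordered correctly, and this determines its outlier.

**Step 4: buckets.** Consider a bucket $B$ made by a clean call with pivot in $K$, with $b=|B\cap K|\ge3$. Let $K_B$ be its largest intersection with a class, and let $i=b-|K_B|$.

Each item of $B\cap K$ is in a different class from at least $i$ others. So at least $ib(b-2)/6\ge ib^2/18$ triples of $B\cap K$ meet more than one class. All of these are spoiled, so $\sum_B ib^2\le18Y$.

At most $ib^2$ triples of $B\cap K$ are not inside $K_B$. By induction on $(B,K_B)$, the bucket contributes at most
$$ib^2+C_1|\mathrm{Err}(K_B)|+C_2(i+|B\setminus K|)|K_B|^2.$$

**Step 5: averaging over $p\in K$.** Put $Z=\sum_{t\in\mathrm{Err}(K)}\omega(t)/k$. By (2), $\mathbb EY\le12Z$. A triple lies in one class only if $p$ is outside its smallest cluster, so
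$$\mathbb E\sum_B|\mathrm{Err}(K_B)|\le|\mathrm{Err}(K)|-Z.$$
With probability at least $1/2$, the anchor lies in the smallest cluster of size greater than $k/2$, and then all classes have size at most $k/2$. Hence $\mathbb E\max_B|K_B|^2\le\frac58k^2$. For an absolute constant $C_0$, the total is at most
$$C_1|\mathrm{Err}(K)|+\left(C_0+\tfrac58C_2\right)jk^2+\bigl(12(19+18C_2)-C_1\bigr)Z.$$
Take $C_2=8C_0/3$ and $C_1=12(19+18C_2)$. ∎

By (1), Build has expected cost $O(\mathrm{OPT})$.

For quartets, choose a uniform item $r$, regard the quartets containing $r$ as triplets rooted at $r$, and run Build. As in [21], an optimal unrooted tree $T^*$ has expected triplet cost $4\,\mathrm{OPT}/n$. Every quartet on which the output and $T^*$ differ contains a triple on which their rooted versions differ. The quartet distance is therefore at most $n$ times the triplet distance, and again the expected cost is $O(\mathrm{OPT})$.

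## 3. Subproblems

Sections 3–6 concern quartets on a ground set $V$.

A *subproblem* $I$ partitions $V$ into a set $U$ of $m$ *free leaves* and $\tau\le2$ nonempty blocks, called *terminals*, each of size at least $m/20$. Its leaf set $L$ consists of the free leaves and the terminals. It is *trivial* if $|L|\le3$. We assume otherwise, so $m\ge2$.

A quartet of $V$ is *live* if it has at most one element in each terminal. It is *principal* if it has exactly one in each terminal. Each live quartet projects to a 4-subset of $L$, so a tree on $L$ gives it a topology. In a subproblem, cost, $d$ and $\mathrm{OPT}(I)$ count live quartets only.

Let $M$ be the number of live quartets, and $D_z$ the number containing $z\in V$. For free leaves, $D_z$ has a common value $D$. For a tree $T$ on $L$, write
$$c=\operatorname{cost}(T),\qquad \rho=\frac cM,\qquad \varphi_z=\frac1{D_z}\sum_{\text{live }q\ni z}\operatorname{err}_T(q).$$

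**Lemma 4.**

(a) $2M\le mD\le4M$, and two given free leaves lie in at most $6D/m$ live quartets.

(b) $M=\Theta(m^{4-\tau}\Pi)$, where $\Pi$ is the product of the terminal sizes. For each $z$, an $\Omega(1)$ fraction of the live quartets containing $z$ are principal.

(c) $\sum_{x\in U}\varphi_x\le2\rho m$, and the average of $\varphi_z$ over a terminal is $O(\rho)$.

*Proof.* Each live quartet has between two and four free leaves. Double counting and symmetry give (a) and the first part of (c).

There are $\binom m{4-\tau}\Pi$ principal quartets. Omitting a terminal $t$ replaces a factor $|t|$ in this count by $O(m)=O(|t|)$. The same is true with $z$ prescribed. This gives (b).

Finally, $D_z$ is constant on a terminal $t$, with $\sum_{z\in t}D_z=\Omega(M)$ and $\sum_{z\in t}D_z\varphi_z\le c$. ∎

### Moving leaves

For a free leaf $x$ and an edge $e$ of $T$, form $T[x\to e]$ by subdividing $e$, attaching a new copy of $x$ there, and deleting the old copy. Let $f_x(e)$ be the average error of $T[x\to e]$ on the live quartets containing $x$. At the pendant edge of $x$, it equals $\varphi_x$.

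To move a set $W$ to edges $(e_x)_{x\in W}$, first attach all new copies at distinct subdivision points, and then delete all old copies. The result $T'$ agrees with $T$ on quartets avoiding $W$. It agrees with $T[x\to e_x]$ on quartets meeting $W$ only in $x$. By Lemma 4(a), for any weights $w(q)\in[0,8]$ on live quartets,
$$\sum_qw(q)\,(\operatorname{err}_{T'}-\operatorname{err}_T)(q)\le\sum_{x\in W}\sum_{q\ni x}w(q)\,(\operatorname{err}_{T[x\to e_x]}-\operatorname{err}_T)(q)+O\!\left(\frac Dm\right)\binom{|W|}2.\tag{3}$$

Query $s$ independent uniform live quartets containing $x$, and let $\hat f_x(e)$ be the fraction of answers that differ from $T[x\to e]$. The sample involves at most $3s$ other leaves. Its pattern of disagreements depends only on where $x$ attaches to the restriction of $T$ to those leaves, so there are at most $6s$ patterns. The Vapnik–Chervonenkis inequality [9, Theorem 12.5] bounds the probability of a uniform deviation above $\eta$ by $8Ne^{-s\eta^2/32}$ when there are at most $N$ patterns. Thus
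$$\Pr\Bigl[\max_e|\hat f_x(e)-f_x(e)|>\eta\Bigr]\le48s\,e^{-s\eta^2/32}.\tag{4}$$

### Splitting

From now on, a *pivot* is a set $P=\{p_1,p_2,p_3\}\subseteq L$ containing all terminals. In any tree on $L$, the three branches at the median vertex of $P$ divide the leaves and edges into three *sides*, with $p_i$ on side $i$. The side of a leaf $x\notin P$ is determined by the topology on $P\cup\{x\}$.

The pivot is *$\beta$-balanced* if every side has at most $\beta m$ free leaves. There is one exception: when $\tau=2$, the side without a terminal is unrestricted.

*Splitting* at $P$ produces children $I_1,I_2,I_3$. The child $I_i$ keeps the leaves of side $i$ and merges everything else into one new terminal. It inherits branch $i$ of the tree, with the median as the new leaf.

A live quartet with at least three leaves on side $i$ stays live in $I_i$ and in no other child. Every other live quartet is *decided*: the sides determine its topology. Trees for the three children can be glued at their new terminals, and every tree with these sides arises in this way. Its cost is the cost of the decided quartets plus the three child costs (compare [7]).

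**Lemma 5.** A uniform pivot is $0.9$-balanced with probability at least $1/2$. There is an absolute $\lambda\in[1/2,1)$ such that splitting at any $0.95$-balanced pivot has these properties:

(a) The children are subproblems.

(b) For every $z\in V$, at most $\lambda D_z$ quartets containing $z$ stay live.

*Proof.* Consider a restricted side, say side 1. One of the other pivot leaves, say $p_3$, is free. Condition on $p_1,p_2$ and root the tree at $p_1$. The complement of side 1 is the smallest cluster containing $p_2$ and $p_3$.

If side 1 has more than $0.9m$ free leaves, then $m>10$, and $p_3$ lies in the largest cluster that contains $p_2$ and has fewer than $0.1m$ free leaves. This has probability at most $0.1m/(m-2)\le1/8$. A union bound proves the first assertion.

(a) Each side has at most one old terminal. Each new terminal contains at least $m/20$ free leaves or an old terminal.

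(b) By Lemma 4(b), it suffices to show that a constant fraction of the principal quartets containing $z$ are decided.

- If $m<60$, use those projecting to a set $P\cup\{x\}$ that contains the leaf of $z$.
- If $\tau=2$, a principal quartet stays live only if its free leaves $x,y$ are both on the side of the same terminal. For fixed $x$, this holds for at most a $0.95$ fraction of $y$.
- Otherwise, the side with the most free leaves and its complement each have at least $m/20\ge3$ free leaves. At most two leaves are prescribed, namely the leaf of $z$ and the terminal. A constant fraction of their completions have exactly two leaves on this side, and these are decided. ∎

## 4. An additive approximation

The next lemma combines the skeleton idea of [14] with the blockwise sampling of [12].

**Lemma 6.** For any subproblem and $\gamma\in(0,1)$, one can find a tree of expected cost at most $\mathrm{OPT}(I)+\gamma M$ using $m\operatorname{poly}(1/\gamma)$ queries and $m\,2^{\operatorname{poly}(1/\gamma)}$ time.

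*Proof.* Let $k=\lceil C/\gamma\rceil$ for a large constant $C$. We list $2^{\operatorname{poly}(k)}$ trees, the best of which has expected cost at most $\mathrm{OPT}(I)+O(M/k)$. By Hoeffding's inequality, choosing among them with $\operatorname{poly}(k)$ fresh uniform queries adds $O(M/k)$ in expectation. If $m\le k^2$, list all trees. So assume $m>k^2$.

A *skeleton* $S$ is a tree whose leaves are the terminals and $k$ anonymous leaves. Fix an order on $U$ and an orientation of the edges of $S$. An assignment $\sigma:U\to E(S)$ defines a tree $T_{S,\sigma}$: attach each $x$ at its own subdivision point of $\sigma(x)$, in the fixed order, and delete the anonymous leaves. For fixed $S$, the topology of a quartet depends only on the values of $\sigma$ at its free leaves.

*A good skeleton exists.* Let $T^*$ be optimal and let $R$ be a uniform $k$-subset of $U$. Let $S$ be the restriction of $T^*$ to $R$ and the terminals. For $x\notin R$, let $\sigma^0(x)$ be the edge of $S$ where $x$ attaches in $T^*$. Define $\sigma^0$ arbitrarily on $R$.

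The trees $T_{S,\sigma^0}$ and $T^*$ agree on every quartet whose free leaves avoid $R$ and receive distinct edges. A fixed quartet meets $R$ with probability at most $4k/m=O(1/k)$. Two leaves $x,y\notin R$ receive the same edge only if they are within distance 3 in the restriction of $T^*$ to $R\cup\{x,y\}$ and the terminals. That tree has $O(k)$ such pairs. By exchangeability, this event has probability $O(1/k)$ for uniform $x,y$. Hence some $(S,\sigma^0)$ has cost at most $\mathrm{OPT}(I)+O(M/k)$. Fix it.

*Finding an assignment.* Divide $U$ into blocks $U_1,\dots,U_k$ of size $O(m/k)$, and fix $x_0\in U$. For each $j$, draw $k^4$ uniform live quartets containing $x_0$, and let $R_j$ be the set of their free leaves. For each $x\in U_j$, apply the transposition $(x_0\,x)$ to these quartets and query them. This gives a uniform sample of live quartets containing $x$ whose other free leaves lie in $R_j$.

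Given $\sigma^{j-1}$, define $\sigma^j$ by reassigning every $x\in U_j$ to the edge with the least error on its sample, evaluated with the other leaves placed by $\sigma^{j-1}$. The sample is independent of $\sigma^{j-1}$. Each of the $O(k)$ estimates for $x$ has standard deviation at most $k^{-2}$, so their expected maximum error is $O(1/k)$.

Changing $x$ alone therefore raises the expected cost by at most $O(D/k)$. Quartets with at least two leaves in $U_j$ number $O(M/k^2)$. Summing over all leaves and blocks, $\sigma^k$ has expected cost at most $\mathrm{OPT}(I)+O(M/k)$.

Given the samples, $\sigma^k$ is determined by $S$ and the restrictions $\sigma^{j-1}|R_j$. Enumerate all $2^{\operatorname{poly}(k)}$ possibilities. They all use the same queries. ∎

## 5. Comparing placements in two trees

Let $T$ have cost $\rho M$, and let $T^*$ be optimal for the subproblem. Stars denote quantities computed in $T^*$. For a pivot $P$ and a free leaf $x\notin P$, define
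$$b_i(x)=\min\{f_x(e): e\text{ is on side }i\text{ of }T\},$$
and define $b_i^*(x)$ in the same way. Let $B$ be the set of free leaves whose sides in $T$ and $T^*$ differ.

The edges of the two trees need not correspond. Nevertheless, these minima are close for all leaves at once.

**Lemma 7.** Let $\rho>0$ be below a sufficiently small absolute constant, and put $\xi=4\rho^{1/18}$. Let $P$ be uniform among the $0.9$-balanced pivots of $T$. Then
$$\Pr[x\in B]=O(\varphi_x+\varphi_x^*)\qquad\text{for all }x\in U.\tag{5}$$
Moreover, with probability $1-O(\xi)$ the pivot is *faithful*, meaning that
$$|B|\le\xi m\qquad\text{and}\qquad |b_i(x)-b_i^*(x)|\le\xi\quad\text{for all }x\in U\setminus P\text{ and all }i.$$

*Proof.* Conditioning on balance at most doubles probabilities. For a uniform pivot not containing $x$, the set $P\cup\{x\}$ is the projection of a uniform principal quartet containing $x$. So (5) follows from (1) and Lemma 4(b).

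Put $u=\lfloor\rho^{-1/6}\rfloor$. Call the subproblem *flat* if it has two terminals, both of size at least $um$. Define a family $Q$ of 4-subsets of $L$ as follows:

- in the flat case, the sets containing both terminals;
- otherwise, the sets containing a fixed largest terminal, or all sets if $\tau=0$.

By Lemma 4(b), a set $q\in Q$ with $j(q)$ free leaves is the projection of $\Omega(M/(um^{j(q)}))$ live quartets. Here we use that any terminal omitted by $q$ has size less than $um$.

Let $\Delta\subseteq Q$ consist of the sets on which $T$ and $T^*$ differ. Since $d(T,T^*)\le2\rho M$, we get $\sum_{q\in\Delta}m^{-j(q)}=O(u\rho)$. Define
$$\kappa(P)=\sum_{q\in\Delta}m^{-|q\setminus P|}.$$
A fixed set of $i$ free leaves lies in $P$ with probability at most $2(3/m)^i$. Summing over subsets of each $q$ gives $\mathbb E\kappa(P)=O(u\rho)$. By Markov's inequality,
$$\kappa(P)\le\tfrac12(6u)^{-4}$$
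except with probability $O(u^5\rho)=O(\xi)$. We show that every such pivot is faithful.

If $x\in B$, then $P\cup\{x\}\in\Delta$. Hence $|B|/m\le\kappa(P)\le\xi$.

Now fix $x\in U\setminus P$. For the analysis only, sample $u$ uniform live quartets containing $x$, with their answers. Let $Y\subseteq L\setminus\{x\}$ consist of $P$ and the other leaves of their projections. By symmetry, a fixed set of $i$ free leaves outside $P$ lies in $Y$ with probability at most $(3u/(m-1))^i\le(6u/m)^i$. So $Y$ contains a member of $\Delta$ with probability at most $(6u)^4\kappa(P)\le1/2$.

In the flat case, a sampled quartet is non-principal with probability $O(1/u)$. Since $u$ is large, (4) and Markov's inequality show that some sample has all of these properties:

1. $Y$ contains no member of $\Delta$.
2. $\hat f_x$ and $\hat f_x^*$ are uniformly within $u^{-1/3}$ of $f_x$ and $f_x^*$, respectively.
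3. In the flat case, at most a $u^{-1/3}$ fraction of the sample is non-principal.

Fix such a sample and an edge $e$ of $T$. We find a corresponding edge $e^*$ of $T^*$.

In the non-flat case, $T|Y=T^*|Y$, because a tree is determined by its quartets containing one fixed leaf. So we can choose $e^*$ such that $T[x\to e]$ and $T^*[x\to e^*]$ agree on $Y\cup\{x\}$.

In the flat case, principal quartets encode exactly the weak order in which free leaves attach to the path between the terminals. By property 1, both trees give the same weak order on $Y\cap U$. In $T[x\to e]$, the leaf $x$ is either tied with some $y\in Y\cap U$ or lies in a gap of this order, possibly an end gap. Take $e^*$ to be the pendant edge of $y$, or a path edge in that gap, respectively. The two new trees then agree on all principal quartets within $Y\cup\{x\}$.

In both cases the new trees agree on $P\cup\{x\}$, so $e$ and $e^*$ are on the same side. Properties 2 and 3 give $|f_x(e)-f_x^*(e^*)|\le3u^{-1/3}\le\xi$. Thus $b_i^*(x)\le b_i(x)+\xi$. Exchanging the trees gives the reverse inequality. ∎

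## 6. Improving a tree

Let $a>0$ be below a sufficiently small absolute constant, and set
$$\alpha=\tfrac1{36},\qquad\delta=a^{72},\qquad s=\lceil a^{-3}\rceil,\qquad s_1=\lceil\delta^{-2}\rceil,\qquad\gamma=\frac a{s_1^2+10s^2}.$$

**Improve$(I,T)$.** If $I$ is trivial, return $T$. Otherwise:

1. Query $s_1$ uniform live quartets. If at least two answers differ from $T$, *stop*: return the tree given by Lemma 6.
2. Choose a uniform $0.9$-balanced pivot $P$ of $T$.
3. Independently for each $x\in U\setminus P$, compute $\hat f_x$ from $s$ queries and let $e_x$ minimize it. Put $x$ in $W$ if $\hat f_x(e_x)<\hat f_x(e)-4a$ for every edge $e$ on the side of $x$.
4. If $|W|>m/20$, stop as in step 1.
5. Move $W$ to the edges $e_x$, obtaining $T'$. Split $T'$ at $P$, run Improve on each child with its inherited tree, and glue the results.

In step 5 the pivot is $0.95$-balanced in $T'$, so Lemma 5 applies.

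**Theorem 8.** The expected cost of Improve$(I,T)$ is at most $\mathrm{OPT}(I)+O(\sqrt a)\operatorname{cost}(T)$.

### 6.1 Setup

For the analysis, generate $P$, $W$ and $T'$ even when the algorithm stops. Call $x$ *accurate* if $\max_e|\hat f_x(e)-f_x(e)|\le a$. By (4), $x$ is inaccurate with probability at most $a^2/s^4$.

If $x\in W$, then more than $4as\ge4$ of its answers differ from $T$. Markov's inequality and union bounds give, for every fixed $P$,
$$\Pr[x\in W]\le\min\left\{\frac{\varphi_x}{4a},\ (s\varphi_x)^2,\ (s\varphi_x)^4\right\},\qquad \mathbb E|W|\le\frac{\rho m}{2a}.\tag{6}$$
Taking the geometric mean of $a^2/s^4$ and $(s\varphi_x)^4$ gives
$$\Pr[x\in W\text{ and }x\text{ is inaccurate}]\le a\varphi_x^2.\tag{7}$$
If $x\in W$ is accurate, its gain $g_x=\varphi_x-f_x(e_x)$ exceeds $2a$.

Define
$$\Phi=\sum_{z\in V}D_z\varphi_z^{1+\alpha},\qquad \Psi=\sum_{z\in V}D_z\bigl(2\varphi_z-\varphi_z^{1+\alpha}\bigr)=8c-\Phi.$$
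Both are zero for trivial subproblems. The sums include the elements inside terminals. By Jensen's inequality and $\varphi_z\le1$,
$$\Phi\ge4c\rho^\alpha\ge M\rho^2,\qquad\Phi\ge D\sum_{x\in U}\varphi_x^{3/2}\ge D\sum_{x\in U}\varphi_x^2,\qquad\Phi\le\Psi\le8c.\tag{8}$$

The *loss* of a call that stops is its output cost minus $\mathrm{OPT}(I)$. The loss of a call that splits is the least cost of a tree with the same sides as $T'$, minus $\mathrm{OPT}(I)$. By the cost decomposition in §3, the final cost exceeds $\mathrm{OPT}(I)$ by exactly the sum of the losses of all calls.

We show that a call loses $O(\sqrt a\,\Phi)$ and uses up $\Omega(\Phi)$ of the potential $\Psi$.

### 6.2 The loss of one call

**Lemma 9.** The expected loss of a call is $O(\sqrt a\,\Phi)$.

*Proof.* By (6), the call stops with probability at most $(s_1\rho)^2+20s^2\sum_x\varphi_x^2/m$. By Lemma 6, (8) and $M/m\le D/2$, stopping contributes at most $\gamma(s_1^2+10s^2)\Phi=a\Phi$.

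It remains to bound the loss from splitting. If $\rho=0$, then $T$ is optimal and nothing moves. If $\rho>\delta$, the call passes step 1 with probability at most
$$(1+s_1)(1-\delta)^{s_1-1}\le a\delta^2\le a\Phi/M,\tag{9}$$
and its loss is at most $M$.

So assume $0<\rho\le\delta$ and apply Lemma 7. We have $\rho^\alpha\le a^2$ and
$$\xi=4\rho^{2\alpha}\le4a^2\rho^\alpha\le a.$$

*Unfaithful pivots.* The loss is at most $\operatorname{cost}(T')\le c+D|W|$. For each $P$, this has expectation $O(c/a)$ by (6). Unfaithful pivots therefore contribute $O(\xi c/a)=O(a\Phi)$.

*Faithful pivots.* For $x\in U\setminus P$, let $i(x)$, $j(x)$ and $k(x)$ be its sides in $T$, $T^*$ and $T'$, respectively. Since $T^*$ is optimal,
$$\varphi_x^*=b^*_{j(x)}(x)=\min_i b_i^*(x)\le b^*_{i(x)}(x)\le\varphi_x+\xi.\tag{10}$$

In $T^*$, move each $x$ with $k(x)\ne j(x)$ to its best edge on side $k(x)$. All these leaves lie in $B\cup W$, and the resulting tree has the same sides as $T'$. Put $\ell_x=b^*_{k(x)}(x)-\varphi_x^*\in[0,1]$. By (3), the loss is at most
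$$D\sum_x\ell_x+O(D/m)\binom{|B\cup W|}2.\tag{11}$$

Given $P$, the events $x\in W$ are independent. So the last term has conditional expectation $O(M(|B|/m+\rho/a)^2)$. We have $|B|\le\xi m$ for faithful pivots, and $\mathbb E|B|=O(\rho m)$ by (5). This term therefore contributes $O(c\xi+c\rho/a^2)=O(a\Phi)$.

For the first term, suppose that $x$ is accurate. Its empirical minimum on each side $i$ is then within $a+\xi\le2a$ of $b_i^*(x)$. This has two consequences:

- Side $j(x)$ is empirically within $4a$ of the best side. So if $x\notin B$, it does not move and $\ell_x=0$.
- Side $k(x)$ is empirically within $4a$ of the best side by construction, so $\ell_x\le8a$.

Any leaf that does not move has $\ell_x\le\varphi_x+\xi$ by (10), and has $\ell_x=0$ if it is outside $B$. An accurate leaf that moves has $\varphi_x>2a$. Hence an accurate $x\in B$ satisfies
$$\ell_x\le\min(8a,\,4\varphi_x+\xi)\le6\sqrt{a\varphi_x}+\xi.$$
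An inaccurate leaf of $B$ that does not move contributes at most $a(\varphi_x+\xi)$ in expectation. Inaccurate leaves that move are covered by (7). Altogether, for faithful $P$,
$$\mathbb E[\ell_x\mid P]\le \mathbf 1_{x\in B}\cdot O\bigl(\sqrt{a\varphi_x}+\xi\bigr)+a\varphi_x^2.$$

If $x\in B$ for some faithful pivot, then $\varphi_x^*\le\varphi_x+\xi$ by (10). Considering the cases $\varphi_x\ge\xi$ and $\varphi_x<\xi$ gives
$$(\varphi_x+\varphi_x^*)\sqrt{\varphi_x}\le3\varphi_x^{3/2}+(\varphi_x+\varphi_x^*)\sqrt\xi.$$
Now average over $P$, using (5), $\xi\le\sqrt{a\xi}$ and $D\sum_x(\varphi_x+\varphi_x^*)\le8c$. The first term of (11) contributes
$$O\Bigl(\sqrt a\,D\sum_x\varphi_x^{3/2}+\sqrt a\,c\sqrt\xi\Bigr).$$
Since $\sqrt\xi=2\rho^\alpha$, this is $O(\sqrt a\,\Phi)$ by (8). ∎

### 6.3 The potential decreases

Define the absolute constant $\theta=\lambda^{-\alpha}-1>0$. Since $\lambda\ge1/2$, we have $(1+\theta)(1+\alpha)\le2$. Let $\Psi_{\rm next}$ be the total potential of the children with their inherited trees, or zero if the call stops.

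**Lemma 10.** $\mathbb E\,\Psi_{\rm next}\le\Psi-\theta\Phi/2$.

*Proof.* If $\rho>\delta$, then $\Psi_{\rm next}\le8M$ and (9) give $\mathbb E\Psi_{\rm next}\le8a\Phi$. This suffices because $\Psi\ge\Phi$. So assume $\rho\le\delta$.

The function $G(y)=2y-(1+\theta)y^{1+\alpha}$ is nonnegative, increasing and concave on $[0,1]$. Let $\varphi'_z$ be the value of $\varphi_z$ for $T'$, and put
$$\Gamma=\sum_zD_zG(\varphi_z)=\Psi-\theta\Phi,\qquad \Gamma'=\sum_zD_zG(\varphi_z').$$

*The split gives $\Psi_{\rm next}\le\Gamma'$.* Fix $z$. Suppose that $N_i$ live quartets of child $i$ contain $z$, with total error $c_i$. Put $y=\sum_ic_i/D_z$, so that $y\le\varphi'_z$. By Lemma 5, $\sum_iN_i\le\lambda D_z$. Omitting terms with $N_i=0$, Hölder's inequality gives
$$\sum_i\left(2c_i-\frac{c_i^{1+\alpha}}{N_i^\alpha}\right)\le2D_zy-\frac{(D_zy)^{1+\alpha}}{(\lambda D_z)^\alpha}=D_zG(y)\le D_zG(\varphi_z').$$
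Sum over $z$. If the call stops, the inequality holds because $\Gamma'\ge0$.

*The moves give $\mathbb E\Gamma'\le\Gamma+O(a\Phi)$.* By concavity,
$$\Gamma'-\Gamma\le\sum_qw(q)\,(\operatorname{err}_{T'}-\operatorname{err}_T)(q),\qquad w(q)=\sum_{z\in q}G'(\varphi_z)\in[0,8].$$
For $q\ni x$, we have $w(q)=w_x-O\bigl(\sum_{z\in q\setminus\{x\}}\varphi_z^\alpha\bigr)$, where $w_x=6+G'(\varphi_x)\in[6,8]$.

A uniform live quartet containing $x$ contains another given free leaf with probability at most $6/m$. It contains a given element of a terminal $t$ with probability at most $1/|t|$. By Lemma 4(c) and Jensen's inequality, the average of $|w(q)-w_x|$ over $q\ni x$ is thus $O(\rho^\alpha)$.

Fix $P$ and apply (3). By independence and (6), $\mathbb E\binom{|W|}2\le(\rho m/a)\,\mathbb E|W|$. Hence
$$\mathbb E[\Gamma'-\Gamma]\le D\;\mathbb E\sum_{x\in W}\bigl(-w_xg_x+O(\rho^\alpha+\rho/a)\bigr).$$
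An accurate leaf contributes at most $-12a+O(a^2)<0$ to the sum. An inaccurate leaf contributes $O(1)$. By (7), the expectation is at most $O(aD\sum_x\varphi_x^2)=O(a\Phi)$.

Thus $\mathbb E\Psi_{\rm next}\le\Psi-\theta\Phi+O(a\Phi)$, which proves the lemma for small $a$. ∎

*Proof of Theorem 8.* Let $C$ be the constant in Lemma 9. We show by induction on $|L|$ that the expected total loss is at most $(2C\sqrt a/\theta)\Psi$. By Lemmas 9 and 10, it is at most
$$C\sqrt a\,\Phi+\frac{2C\sqrt a}{\theta}\left(\Psi-\frac{\theta\Phi}2\right)=\frac{2C\sqrt a}{\theta}\,\Psi.$$
Finally, $\Psi\le8\operatorname{cost}(T)$. ∎

### 6.4 Queries and time

Suppose the initial subproblem has $n$ free leaves. A child has at most $0.95m$ free leaves, unless its parent has two terminals and it has one. In that case its own children shrink by this factor. So the depth is $O(\log n)$.

Calls at the same depth have disjoint free sets, and so do all calls that stop. Apart from its use of Lemma 6, a call makes at most $s_1+sm$ queries. This gives $\operatorname{poly}(1/a)\,n\log n$ queries in total.

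Again apart from Lemma 6, a call takes expected time $m\operatorname{poly}(1/a)$ on a word RAM:

- Choose the pivot by rejection sampling.
- Preprocess $T$ in linear time for constant-time lowest common ancestor queries. For each $x$, step 3 needs only the restriction of $T$ to $P$ and the sampled leaves.
- Store $V$ in a cyclic array in which $U$ and each terminal are arcs. When splitting, reorder $U$ so that each side, including its terminal, is an arc. Its complement is then also an arc. Uniform live quartets can therefore be sampled in constant expected time.

The total expected time is $\operatorname{poly}(1/a)\,n\log n+2^{\operatorname{poly}(1/a)}n$.

## 7. Proofs of the main results

*Proof of Theorem 1.* Let $a$ be a sufficiently small constant times $\varepsilon^2$. Section 2 gives a tree $T_0$ of expected cost $O(\mathrm{OPT})$.

For quartets, apply Improve to $T_0$ with $V=X$ and no terminals. Theorem 8 and §6.4 give the result.

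For triplets, add a terminal $H$ of $h\ge n$ dummy elements and attach it at the root of $T_0$. Answer a quartet with one element of $H$ by querying its other three items and pairing the dummy with their outlier. Answer quartets inside $X$ by $\bot$. The subproblem cost is $h$ times the triplet cost, plus $\binom n4$. Dividing Theorem 8 by $h$ gives, in triplet cost and for fixed $T_0$,
$$\mathbb E\operatorname{cost}(T)\le\mathrm{OPT}+O(\sqrt a)\operatorname{cost}(T_0)+O(n^4/h).$$

Let $h\to\infty$. Improve uses terminal sizes only to draw samples, and their number is bounded independently of $h$. Each sample meets $H$ with probability tending to 1. So the output distribution converges to that of the algorithm that conditions every sample on meeting $H$. We run this limiting algorithm, which needs only one symbolic dummy. It has the same resource bounds and satisfies the inequality without the last term. Averaging over $T_0$ finishes the proof. ∎

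*Proof of Corollary 2.* For (1), answer a triplet query by reading three similarities, and return $\bot$ if their maximum is not unique. Part (2) is the case of deterministic answers. For (3), answer each query from a uniformly random input tree, using lowest common ancestor queries.

For (4), quicksort gives an order with $O(\mathrm{OPT})$ backward arcs in expectation [3]. Its expected time is $O(n\log n)$ by $(*)$. Add two terminals $H_1,H_2$ of size $h$, and represent the order as a caterpillar between them. For $h_i\in H_i$, answer $\{h_1,x,y,h_2\}$ by $h_1x|yh_2$ if the arc goes from $x$ to $y$. Answer all other quartets by $\bot$.

A tree induces a weak order along the path between the terminals. Its cost is $h^2$ times the number of backward or tied pairs, plus $O(hn^3+n^4)$. Apply Theorem 8 and let $h\to\infty$ as above. Breaking ties arbitrarily does not increase the cost. ∎

## References

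1. N. Ailon. An active learning algorithm for ranking from pairwise preferences with an almost optimal query complexity. *JMLR* 13, 2012. arXiv:1011.0108.
2. N. Ailon, R. Begleiter, E. Ezra. Active learning using smooth relative regret approximations with applications. *JMLR* 15, 2014.
3. N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. *JACM* 55, 2008.
4. D. Arvanitakis, V. Chatziafratis, Y. Luo, K. Makarychev. Optimal phylogenetic reconstruction from sampled quartets. arXiv:2604.17461, 2026.
5. M. Bansal, J. Dong, D. Fernández-Baca. Comparing and aggregating partially resolved trees. *Theoret. Comput. Sci.* 412, 2011.
6. V. Berry, T. Jiang, P. Kearney, M. Li, T. Wareham. Quartet cleaning: improved algorithms and simulations. *ESA*, 1999.
7. D. Bryant, M. Steel. Constructing optimal trees from quartets. *J. Algorithms* 38, 2001.
8. J. Byrka, S. Guillemot, J. Jansson. New results on optimizing rooted triplets consistency. *Discrete Appl. Math.* 158, 2010.
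9. L. Devroye, L. Györfi, G. Lugosi. *A Probabilistic Theory of Pattern Recognition*. Springer, 1996.
10. E. Emamjomeh-Zadeh, D. Kempe. Adaptive hierarchical clustering using ordinal queries. *SODA*, 2018. arXiv:1708.00149.
11. B. Eriksson, G. Dasarathy, A. Singh, R. Nowak. Active clustering: robust and efficient hierarchical clustering using adaptively selected similarities. arXiv:1102.3887, 2011.
12. O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *JACM* 45, 1998.
13. T. Jiang, P. Kearney, M. Li. Some open problems in computational molecular biology. *J. Algorithms* 34, 2000.
14. T. Jiang, P. Kearney, M. Li. A polynomial time approximation scheme for inferring evolutionary trees from quartet topologies and its application. *SIAM J. Comput.* 30, 2001.
15. M. Karpinski, W. Schudy. Approximation schemes for the betweenness problem in tournaments and related ranking problems. arXiv:0911.2214, 2009.
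16. C. Kenyon-Mathieu, W. Schudy. How to rank with few errors. *STOC*, 2007.
17. A. Krishnamurthy, S. Balakrishnan, M. Xu, A. Singh. Efficient active algorithms for hierarchical clustering. *ICML*, 2012. arXiv:1206.4672.
18. M. Lafond, C. Scornavacca. On the weighted quartet consensus problem. *Theoret. Comput. Sci.* 769, 2019. arXiv:1610.00505.
19. C.-C. Lin. A logarithm-free subexponential algorithm for minimum quartet inconsistency. arXiv:2611.01569, 2026.
20. S. Snir, R. Yuster. A linear time approximation scheme for maximum quartet consistency on sparse sampled inputs. *SIAM J. Discrete Math.* 25, 2011.
21. G. Wu, J.-H. You, G. Lin. A polynomial time algorithm for the minimum quartet inconsistency problem with O(n) quartet errors. *Inform. Process. Lett.* 100, 2006.
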